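\documentclass[11pt,letterpaper,reqno,oneside]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
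\newcommand{\cY}{\mathcal{Y}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ctr}{\mathbin{\lrcorner}}

\begin{document}

\title[Relative periods and surfaces with $K^2=p_g=1$]{Relative periods of varieties of general type\\ and surfaces with $K^2=p_g=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Mathematics Subject Classification}: 14C34, 14J29, 14D07, 11G35.\\
\mbox{\hspace{11pt}}{\it Key words}: variety of general type, Torelli problem, mixed Hodge structure, Todorov surface, Shafarevich conjecture.}

\begin{abstract}
Let $X$ be a smooth projective variety of general type and let $\omega$ be a nonzero holomorphic form of top degree on $X$. We prove that the periods of $\omega$ relative to its zero set locally determine the birational class of $(X,\omega)$, in every dimension and with no hypothesis on the zero set. In particular, a minimal surface of general type with $p_g=1$ is determined, up to a bounded number of possibilities, by the mixed Hodge structure of the complement of its canonical curve. We then study the failure of the Torelli theorem for ordinary periods. A family of surfaces with $p_g>0$ and constant periods has at most $K^2+1$ moduli, and for $p_g=1$ equality characterizes the surfaces of Kunev and Todorov. As an application, we prove the Shafarevich finiteness conjecture for canonically polarized surfaces with $K^2=p_g=1$.
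\end{abstract}
\maketitle

%----------------------------------------------------------------------
\section*{Introduction}
%----------------------------------------------------------------------

Surfaces of general type with $p_g=1$ are the standard source of counterexamples to Torelli theorems. For $K^2=1$, the period map has degree at least two \cite{Cat80} and has fibres of dimension one and two \cite{Tod80,Usu81}. For $2\leq K^2\leq8$, Todorov found families with $K^2+1$ moduli along which the Hodge structure is constant \cite{Tod81,Mor88}. Recently, Duque Franco, Liendo and Montero showed that the Hodge structure does not determine the automorphism group either: for the most symmetric smooth canonical models with $K^2=p_g=1$, most Hodge isometries are not induced by automorphisms \cite{DLM26}. This raises two questions: which Hodge-theoretic data do determine a variety of general type, and how much can the ordinary periods miss?

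For the first question, Usui proposed the mixed Hodge structure of the complement of a canonical divisor, and proved infinitesimal Torelli theorems for it when the divisor is smooth \cite{Usu83a,Usu83b}. Letizia obtained a generic Torelli theorem of this kind for Kunev surfaces \cite{Let84}. We refer to \cite{PP20,FG24} for recent work on such mixed period maps. When $p_g=1$, however, the canonical divisor cannot be chosen, and it may be singular, reducible or non-reduced. Our first result shows that the proposal works for any canonical divisor, in any dimension.

We work over $\CC$, except in Theorem~\ref{thm:C}. Let $X$ be a smooth projective variety of dimension $n$, let $\omega\neq0$ be a holomorphic $n$-form and let $Z$ be its zero set. Integration over chains with boundary in $Z$ defines a class $[\omega]\in\HH^n(X,Z;\CC)$, whose coordinates are the \emph{relative periods} of $\omega$.

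\begin{introthm}
\label{thm:A}
Let $\cX\to B$ be a smooth projective family of $n$-dimensional varieties of general type over an algebraic variety, and let $\omega$ be a relative $n$-form which does not vanish identically on any fibre. Then $B$ is a finite disjoint union of smooth locally closed subvarieties, over each of which the spaces $\HH^n(X_b,Z_b;\CC)$ form a local system with the following property. If the line $\CC[\omega_b]$ is flat along a holomorphic disc, then any two fibres over the disc are related by a birational map identifying their forms up to a scalar.
\end{introthm}

For $n=1$ this is the local injectivity of period coordinates on the strata of abelian differentials \cite{Vee90}. Theorem~\ref{thm:A} is a local statement, and we do not claim that the mixed period map is injective. It does give a uniform finiteness result: the number of minimal surfaces of general type with $p_g=1$ having a given graded-polarized mixed Hodge structure $\HH^2(S,Z)$ is bounded by an absolute constant (Corollary~\ref{cor:finite}). It also shows that a surface of general type with $p_g>0$ has at most $10\chi+q$ moduli (Corollary~\ref{cor:moduli}). Catanese \cite{Cat84} had obtained the bound $10\chi+q+1$ in the presence of a smooth canonical curve.

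We turn to the second question. The \emph{variation} of a family of surfaces is the dimension of its image in the moduli space. By a \emph{Todorov surface} we mean a minimal surface of general type with $p_g=1$ which is a double cover of a nodal K3 surface, branched along the nodes and a smooth curve. For $K^2=1$ these are the Kunev surfaces, which include the surfaces $X_r$ of \cite{DLM26}.

\begin{introthm}
\label{thm:B}
Consider an irreducible family of minimal surfaces of general type with $p_g>0$, of variation $r$, along which the Hodge structure on $\HH^2$ is locally constant.
\begin{enumerate}[(1)]
\item We have $r\leq K^2+1-q$.
\item Suppose that $p_g=1$, $q=0$, the canonical curve of the general member is smooth, and $r>\frac12K^2+1$. Then there is a fixed K3 surface onto which the general member has a dominant rational map of degree at most
\[\frac{2r-2}{2r-2-K^2}.\]
If moreover $r>\frac34K^2+1$, then the general member is a Todorov surface.
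\item If $p_g=1$ and $r=K^2+1$, then the general member is a Todorov surface. Conversely, every Todorov surface lies in such a family.
\end{enumerate}
\end{introthm}

For $K^2=1$, the two-dimensional fibres of the period map were analysed through explicit equations in \cite{Tod80,Usu81}. The proof of Theorem~\ref{thm:B} uses neither equations nor a classification of the surfaces involved.

Our last result is arithmetic. The Shafarevich conjecture predicts that over a number field there are finitely many canonically polarized varieties with given invariants and given places of bad reduction. For curves this is a theorem of Faltings \cite{Fal83}. Andr\'e \cite{And96} treated polarized K3 surfaces and related varieties through the Kuga--Satake construction, and Javanpeykar and Loughran \cite{JL18} treated sextic surfaces. These proofs rest on a period map with finite fibres, which the surfaces with $K^2=p_g=1$ do not have. Theorem~\ref{thm:B} allows us to overcome this difficulty.

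\begin{introthm}
\label{thm:C}
Let $k$ be a number field and let $R\subset k$ be the ring of integers outside a finite set of places. Up to $k$-isomorphism, there are only finitely many surfaces over $k$ with $K^2=p_g=1$ admitting a smooth projective model over $R$ with relatively ample canonical bundle.
\end{introthm}

The proof of Theorem~\ref{thm:A} is a holomorphic version of Moser's argument \cite{Mos65}. We compute relative cohomology with a logarithmic de Rham complex twisted by the zeros of $\omega$, and we choose the twist so that an Akizuki--Nakano theorem applies. For Theorem~\ref{thm:B}, constant periods give a foliation on the total space of the family, which folds each surface along its canonical curve. We prove that the graph of the resulting local involution is algebraic, by the method of counting sections used by Bost \cite{Bos01} and by Bogomolov and McQuillan \cite{BM16} for leaves of foliations. The K3 surface is then obtained as a quotient.

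Section~\ref{sec:prelim} collects the tools we need, and Section~\ref{sec:local} contains the proof of Theorem~\ref{thm:A}. Its numerical consequences for surfaces are drawn in Section~\ref{sec:bounds}. Theorems~\ref{thm:B} and~\ref{thm:C} are proved in Sections~\ref{sec:large} and~\ref{sec:arith}.

%----------------------------------------------------------------------
\section{Preliminaries}
\label{sec:prelim}
%----------------------------------------------------------------------

We use the following form of the logarithmic Akizuki--Nakano theorem \cite{AMPW23}, which goes back to work of Esnault and Viehweg.

\begin{theorem}[Arapura--Matsuki--Patel--W{\l}odarczyk]
\label{thm:vanishing}
Let $Y$ be a smooth projective variety of dimension $n$, let $\Delta$ be a simple normal crossing divisor and let $A$ be an ample $\QQ$-divisor supported on $\Delta$. Then
\[\HH^j\bigl(Y,\Omega^i_Y(\log\Delta)(-\lceil A\rceil)\bigr)=0\qquad\text{for } i+j<n.\]
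\end{theorem}

Next we recall how twisted logarithmic complexes compute relative cohomology. Let $\cY\to T$ be a smooth projective family of $n$-folds over a disc with coordinate $t$. Let $D$ be a relative simple normal crossing divisor, and let $N$ be an effective integral divisor whose support is exactly $D$.

\begin{lemma}
\label{lem:GM}
The group $\bH^n(\cY,\Omega^\bullet_{\cY/T}(\log D)(-N))$ is the space of holomorphic sections of the flat bundle with fibres $\HH^n(Y_t,D_t;\CC)$. Let $\omega$ be a section of $\Omega^n_{\cY/T}(\log D)(-N)$, and let $v_i$ be lifts of $\partial_t$ tangent to $D$, defined on the members of a Stein cover of $\cY$. Then $\nabla_{\partial_t}[\omega]$ is represented by the \v Cech cocycle
\begin{equation}
\label{eq:cocycle}
\bigl((v_i-v_j)\ctr\omega,\ \mathcal L_{v_i}\omega\bigr),
\end{equation}
where $\mathcal L$ denotes the Lie derivative.
\end{lemma}

\begin{proof}
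Let $z$ be a local coordinate defining a component of $D$. Contraction with $z\partial_z$ is a homotopy between $\mathcal L_{z\partial_z}$ and zero. This operator multiplies a logarithmic form of degree $m$ in $z$ by $m$, and only degrees $m\geq1$ occur in the twisted complexes. Hence both the absolute and the relative twisted complex are exact along $D$. They therefore resolve $j_!\CC$ and the extension by zero of the inverse image of $\cO_T$, respectively, where $j$ is the inclusion of $\cY\smallsetminus D$. This gives the first assertion. As in \cite{KO68}, the Gauss--Manin connection is the connecting homomorphism of
\[0\to dt\wedge\Omega^{\bullet-1}_{\cY/T}(\log D)(-N)\to\Omega^\bullet_{\cY}(\log D)(-N)\to\Omega^\bullet_{\cY/T}(\log D)(-N)\to0.\]
Lifting $\omega$ locally to the absolute form annihilated by $v_i$ gives \eqref{eq:cocycle}.
\end{proof}

\begin{notation}
\label{not:surface}
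If $S$ is a minimal surface of general type and $\omega\neq0$ is a holomorphic two-form, we write $C=\dv\omega$ for the canonical curve, with its scheme structure. We denote by $\gamma$ the sum of the geometric genera of the components of $C_{\mathrm{red}}$.
\end{notation}

We have $\HH^1(S,-K_S)=0$. Hence $h^0(\cO_C)=1$, $h^0(\omega_C)=K^2+1$, and $\HH^1(\cO_S)\to\HH^1(\cO_C)$ is injective. It follows that there is an exact sequence of mixed Hodge structures
\begin{equation}
\label{eq:pair}
0\to\HH^1(S)\to\HH^1(C)\to\HH^2(S,C)\to\HH^2(S)\to\HH^2(C),
\end{equation}
in which $\dim F^1\HH^1(C)=\gamma$. The graded pieces of $\HH^2(S,C)$ of weights $2$, $1$ and $0$ carry natural polarizations. They come from the intersection form of $S$, from that of the normalization of $C_{\mathrm{red}}$, and from the standard form on the cochains of the incidence graph of components and singular points of $C_{\mathrm{red}}$.

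\begin{lemma}
\label{lem:genus}
We have $\gamma\leq K^2+1$, with equality only if $C$ is smooth.
\end{lemma}

\begin{proof}
Let $\nu\colon\widetilde C\to C$ be the normalization of $C_{\mathrm{red}}$. The sheaf $\nu_*\omega_{\widetilde C}=\mathcal Hom(\nu_*\cO_{\widetilde C},\omega_C)$ is a subsheaf of $\omega_C$, and it is a proper subsheaf at each singular point of $C$. This gives the inequality, and shows that in case of equality every singular point of $C$ is a base point of $|\omega_C|$. But $C$ is numerically $2$-connected \cite{Bom73} and is not a smooth rational curve, so $|\omega_C|$ has no base points \cite[Theorem~3.3]{CFHR99}.
\end{proof}

%----------------------------------------------------------------------
\section{The local Torelli theorem for relative periods}
\label{sec:local}
%----------------------------------------------------------------------

In this section we prove Theorem~\ref{thm:A}. By Noetherian induction it suffices to find one nonempty Zariski open subset of $B$ with the required property. We may thus assume that $B$ is smooth and irreducible and shrink it freely. In particular, we assume that the spaces $\HH^n(X_b,Z_b;\CC)$ form a local system.

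\begin{notation}
\label{not:model}
The generic fibre of $\cX\to B$ has a canonical model \cite{BCHM10}. We resolve it, its birational map to the generic fibre and the divisor of $\omega$ by a sequence of blow-ups, and we spread out. After shrinking $B$ we obtain morphisms of projective $B$-schemes
\[\cX\xleftarrow{\ \mu\ }\cY\xrightarrow{\ \pi\ }\cV,\]
birational on all fibres, where $\cY\to B$ is smooth and $\cV\to B$ is a flat family of canonical models. Put
\[K=\dv_{\cY}\omega,\qquad P=\pi^*\dv_{\cV}\omega,\qquad D=\operatorname{Supp}P,\]
and let $\Delta$ be the union of $D$ and the $\pi$-exceptional divisors. We may assume that $\Delta$ has simple normal crossings relative to $B$, and that the exceptional divisors remain exceptional on every fibre. There is an effective $\pi$-exceptional divisor $F$ such that $-F$ is $\pi$-ample.
\end{notation}

The $\QQ$-divisor $P$ is effective. Since $\cV$ has canonical singularities, $K-P$ is effective and $\pi$-exceptional. For sufficiently divisible $m$, the moving part of $|m\mu^*K_{X_b}|$ is $|m\pi^*K_{V_b}|$. Hence $P\leq\mu^*\dv_{\cX}\omega$, so that $\mu(D_b)\subset Z_b$ and $\mu$ induces a morphism of local systems
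\begin{equation}
\label{eq:pull}
\HH^n(X_b,Z_b;\CC)\to\HH^n(Y_b,D_b;\CC).
\end{equation}

The following lemma gives the twist to which we apply Lemma~\ref{lem:GM}.

\begin{lemma}
\label{lem:twist}
Let $N=\lfloor P\rfloor+D$.
\begin{enumerate}[(1)]
\item $N=\lceil A\rceil$ for a $\QQ$-divisor $A$ supported on $\Delta$ and ample on the fibres of $\cY\to B$.
\item $\omega$ is a section of $\Omega^n_{\cY/B}(\log D)(-N)$.
\item The divisor $K+\Delta-N$ is effective and $\pi$-exceptional.
\end{enumerate}
\end{lemma}

\begin{proof}
For small rational $\varepsilon>0$ the divisor $A=(1+\varepsilon)P-\varepsilon^2F$ is relatively ample. If a component of $D$ has coefficient $p$ in $P$, then its coefficient in $A$ lies strictly between $p$ and $\lfloor p\rfloor+1$. All other coefficients of $A$ lie in $(-1,0]$. This proves (1). The divisor $K+D-N=K-\lfloor P\rfloor$ is effective, which is (2). It is exceptional because $P$ and $K$ have the same coefficients along the non-exceptional divisors. Since $\Delta-D$ is exceptional as well, (3) follows.
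\end{proof}

We now pull everything back along a holomorphic map from a disc $T$ to $B$, keeping the same notation.

\begin{proposition}
\label{prop:field}
Suppose that $[\omega_t]\in\HH^n(Y_t,D_t;\CC)$ is flat on $T$. Then $\partial_t$ lifts to a meromorphic vector field $v$ on $\cY$, with poles only along $\pi$-exceptional divisors, such that $\mathcal L_v\omega=0$.
\end{proposition}

\begin{proof}
Consider the complex $\cK^\bullet=\Omega^\bullet_{\cY/T}(\log\Delta)(-N)$ and its subcomplex $\cK^{\geq n-1}=[\cK^{n-1}\to\cK^n]$. By Lemma~\ref{lem:twist}(1), Theorem~\ref{thm:vanishing} applies on each fibre. Since $T$ is Stein, we get $\HH^j(\cY,\cK^i)=0$ for $i+j<n$. Therefore $\bH^{n-1}(\cY,\cK^\bullet/\cK^{\geq n-1})=0$, and the map
\begin{equation}
\label{eq:inj}
\bH^n(\cY,\cK^{\geq n-1})\longrightarrow\bH^n(\cY,\cK^\bullet)
\end{equation}
is injective.

Choose local lifts $v_i$ of $\partial_t$ tangent to $\Delta$. By Lemma~\ref{lem:twist}(2), Lemma~\ref{lem:GM} and the hypothesis, the cocycle \eqref{eq:cocycle} is a coboundary for $\Omega^\bullet_{\cY/T}(\log D)(-N)$, and hence for the larger complex $\cK^\bullet$. It takes values in $\cK^{\geq n-1}$. By the injectivity of \eqref{eq:inj}, there are local sections $\beta_i$ of $\cK^{n-1}$ with
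\[(v_i-v_j)\ctr\omega=\beta_i-\beta_j,\qquad\mathcal L_{v_i}\omega=d\beta_i.\]
As a section of $\Omega^n_{\cY/T}(\log\Delta)$, the form $\omega$ has divisor $K+\Delta$. So contraction with $\omega$ is an isomorphism
\[T_{\cY/T}(-\log\Delta)(K+\Delta-N)\xrightarrow{\ \sim\ }\cK^{n-1}.\]
Write $\beta_i=w_i\ctr\omega$. The fields $v_i-w_i$ glue to a lift $v$ of $\partial_t$, whose poles are exceptional by Lemma~\ref{lem:twist}(3). By Cartan's formula, $\mathcal L_v\omega=\mathcal L_{v_i}\omega-d\beta_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Suppose that the line $\CC[\omega_t]$ is flat along a disc $T$. After multiplying $\omega$ by a nowhere vanishing function on $T$, the class $[\omega_t]$ is flat in $\HH^n(X_t,Z_t;\CC)$. By \eqref{eq:pull} it is also flat in $\HH^n(Y_t,D_t;\CC)$. The field $v$ of Proposition~\ref{prop:field} defines a holomorphic vector field on the complement of a subset of codimension at least two in $\cV$. The space $\cV$ is normal, being flat over $T$ with normal fibres, so $v$ extends to a derivation of $\cO_{\cV}$. As $\cV\to T$ is proper, the flow of $v$ trivializes this family locally on $T$, and it preserves $\omega$. Hence all the pairs $(V_t,\omega_t)$ are isomorphic.
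\end{proof}

%----------------------------------------------------------------------
\section{Bounds for surfaces}
\label{sec:bounds}
%----------------------------------------------------------------------

We keep Notation~\ref{not:surface}. Birational minimal surfaces of general type are isomorphic, so Theorem~\ref{thm:A} becomes a statement about isomorphism classes. We begin with the case $p_g=1$, in which the line $\CC[\omega]=F^2\HH^2(S,C)$ is part of the mixed Hodge structure.

\begin{corollary}
\label{cor:finite}
There is a constant $c$ such that every graded-polarized integral mixed Hodge structure is isomorphic to $\HH^2(S,C)$ for at most $c$ minimal surfaces of general type $S$ with $p_g=1$.
\end{corollary}

\begin{proof}
These surfaces satisfy $K^2\leq9\chi\leq18$, so they occur in finitely many smooth projective families \cite{Gie77}. We stratify the bases so that Theorem~\ref{thm:A} holds and the groups $\HH^2(S,C)$ form admissible graded-polarized variations. Their period maps are definable in an o-minimal structure \cite{BBKT24}. Hence the number of connected components of their fibres is bounded. Two points of such a component are joined by a chain of holomorphic discs contained in it. Along these discs $F^2$ is flat, so the corresponding surfaces are isomorphic.
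\end{proof}

\begin{corollary}
\label{cor:moduli}
A component of the moduli space of surfaces of general type with $p_g>0$ has dimension at most $10\chi+q$.
\end{corollary}

\begin{proof}
Let $m$ be the dimension of the component. Since $\Aut(S)$ is finite, there is a family of pairs $(S,C)$ of dimension $m+p_g-1$ in which each pair occurs finitely many times. By Theorem~\ref{thm:A}, near a general point the map to $\PP(\HH^2(S,C;\CC))$ given by $[\omega]$ has discrete fibres, so it is generically an immersion. By Griffiths transversality its differential takes values in $F^1/\CC[\omega]$. The last map of \eqref{eq:pair} is nonzero, so $\dim F^1\leq(\gamma-q)+(p_g+h^{1,1}-1)$. Using Lemma~\ref{lem:genus} and $h^{1,1}=10\chi-K^2+2q$, we obtain
\[m\leq\gamma-q+h^{1,1}-1\leq10\chi+q.\qedhere\]
\end{proof}

Now let $f\colon\cS\to U$ be a family as in Theorem~\ref{thm:B}. Passing to a subvariety of the base, we may assume that $U$ is smooth of dimension $r$ and quasi-finite over the moduli space. The monodromy preserves the Hodge decomposition, so it is finite, and we make it trivial by an \'etale cover. We then fix a nonzero relative two-form $\omega$ whose class in $\HH^2(S_u,\CC)$ is flat. It is algebraic, since the Gauss--Manin connection is regular.

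\begin{proposition}
\label{prop:immersion}
At a general point $u\in U$, the derivative of the relative periods is an injection
\[\nabla[\omega]\colon T_uU\hookrightarrow F^1\bigl(\HH^1(C_u)/\HH^1(S_u)\bigr).\]
In particular $r\leq\gamma-q\leq K^2+1-q$, and $r=K^2+1$ forces $q=0$ and $C_u$ to be smooth.
\end{proposition}

\begin{proof}
The derivative lies in $F^1\HH^2(S_u,C_u)$ and has zero image in $\HH^2(S_u)$. By \eqref{eq:pair} it lies in the stated space, which has dimension $\gamma-q$. If it had a kernel at the general point, then $[\omega]$ would be flat along some nonconstant disc. By Theorem~\ref{thm:A}, this contradicts the quasi-finiteness of the map to the moduli space. The last assertions follow from Lemma~\ref{lem:genus}.
\end{proof}

%----------------------------------------------------------------------
\section{The largest families with constant periods}
\label{sec:large}
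%----------------------------------------------------------------------

In this section we complete the proof of Theorem~\ref{thm:B}. We keep the family $f\colon\cS\to U$ and the form $\omega$ of Proposition~\ref{prop:immersion}, and we assume that $p_g=1$, that $q=0$ and that the general canonical curve is smooth. We replace $U$ by a small polydisc around a general point. The canonical curves then form a smooth family $\cC\to U$ of connected curves of genus $g=K^2+1$.

Our first step is to extend $\omega$ to the total space.

\begin{lemma}
\label{lem:Omega}
There is a closed holomorphic two-form $\Omega$ on $\cS$ which restricts to $\omega$ on the fibres and satisfies $\Omega\wedge\Omega=0$.
\end{lemma}

\begin{proof}
The sheaf $\Omega^2_\cS$ is filtered with quotients $\Omega^2_{\cS/U}$, $f^*\Omega^1_U\otimes\Omega^1_{\cS/U}$ and $f^*\Omega^2_U$. The first obstruction to lifting $\omega$ is the differential of the period map, which is zero. The second lies in $\Omega^2_U\otimes R^1f_*\cO_\cS=0$. So a lift $\Omega$ exists.

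Since $p_g=1$, the image of $\Omega\wedge\Omega$ in $f^*\Omega_U^2\otimes\Omega^2_{\cS/U}$ is $2f^*\sigma\otimes\omega$ for a two-form $\sigma$ on $U$. Replacing $\Omega$ by $\Omega-f^*\sigma$, we may assume that this image is zero. At a point where $\omega\neq0$, this means that $\Omega$ vanishes on the $\Omega$-orthogonal complement of the tangent plane to the fibre. So $\Omega$ has rank two there, and $\Omega\wedge\Omega=0$.

The image of $d\Omega$ in $f^*\Omega^1_U\otimes\Omega^2_{\cS/U}$ is the derivative of the class of $\omega$ in $\HH^2(S_u,\CC)$, so it vanishes. The next component vanishes because $q=0$. Hence $d\Omega=f^*\tau$ for a three-form $\tau$ on $U$. Finally, $0=d(\Omega\wedge\Omega)=2\Omega\wedge f^*\tau$ gives $\tau=0$.
\end{proof}

For $\xi\in T_uU$ we define a holomorphic one-form $\alpha_\xi=(\widetilde\xi\ctr\Omega)|_{C_u}$, where $\widetilde\xi$ is any local lift of $\xi$. It does not depend on the lift, because $\omega$ vanishes along $C_u$. By the formulas of Cartan and Stokes, the derivative along $\xi$ of the integral of $\omega$ over a relative two-cycle is the integral of $\alpha_\xi$ over its boundary. Proposition~\ref{prop:immersion} therefore shows that
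\[W_u=\{\alpha_\xi:\xi\in T_uU\}\subset\HH^0(C_u,K_{C_u})\]
has dimension $r$.

Let $c\in C_u$ be a point which is not a base point of $W_u$. Then $\Omega|_\cC$ is nonzero at $c$. By Darboux's theorem, near $c$ the form $\Omega$ is the pull-back of the standard two-form by a submersion $\phi$ to $\CC^2$. The fibres of $\phi$ are the leaves of $\ker\Omega$. The restriction $\phi|_\cC$ is a submersion and $\phi|_{C_u}$ is an immersion, while the Jacobian of $\phi|_{S_u}$ vanishes simply along $C_u$. Hence $(\phi,f)$ is locally a double cover ramified along $\cC$. Its deck transformation $\iota$ does not depend on the choice of $\phi$. We thus obtain a germ of involution $\iota$ along the complement of the base points in $\cC$. It fixes $\cC$ pointwise and preserves $f$ and $\Omega$.

The involution need not extend across the base points. The next proposition shows that its graph does, and deduces that the graph is algebraic when there are few base points. From now on we assume that
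\begin{equation}
\label{eq:large}
r>\tfrac12K^2+1=\tfrac12(g+1).
\end{equation}

\begin{proposition}
\label{prop:graph}
The Zariski closure $G_u\subset S_u\times S_u$ of the graph of $\iota$ is an irreducible surface. If $d-1$ denotes the degree of its first projection, then
\[d\leq\frac{2r-2}{2r-2-K^2}.\]
\end{proposition}

\begin{proof}
We drop the index $u$. Let $\mathfrak b$ be the base divisor of $W$, and choose $\xi$ such that $\alpha_\xi$ has the least possible order at every point of $\mathfrak b$. Restrict the family to a disc with coordinate $t$ tangent to $\xi$, so that $S=\{t=0\}$.

Let $z$ be a point of $\mathfrak b$. Take coordinates $(x,y,t)$ centred at $z$ with $\cC=\{y=0\}$, and write
\[\Omega=e\,y\,dx\wedge dy+dt\wedge(a\,dx+a'dy),\]
where $e$ is a unit and $a(x,0,0)\,dx=\alpha_\xi$. The holomorphic vector field
\[v=y\,\partial_t+e^{-1}(a\,\partial_y-a'\partial_x)\]
lies in the kernel of $\Omega$. Let $\Phi_s$ be its flow. For $p=(x,y)\in S$ near $z$ and $s$ near $0$ we have
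\[t(\Phi_s(p))=s\,h(p,s),\qquad h(p,s)=y+\frac{a}{2e}\,s+O(s^2).\]
The hypersurface $\Gamma_z=\{h=0\}\subset S\times\CC$ is smooth, with coordinates $(x,s)$. It contains a neighbourhood of $z$ in $C$ as the curve $\{s=0\}$, and it maps to $S\times S$ by $(p,s)\mapsto(p,\Phi_s(p))$. On $\Gamma_z$ we have
\begin{equation}
\label{eq:glue}
y=-\frac{a(x,0,0)}{2e(x,0,0)}\,s+O(s^2).
\end{equation}
Near a point of $C\smallsetminus\{z\}$, the first projection $\Gamma_z\to S$ is therefore an isomorphism. There $v\neq0$, so for small $s\neq0$ the points $p$ and $\Phi_s(p)$ are distinct points of $S$ in the same fibre of $\phi$. Thus $\Phi_s(p)=\iota(p)$.

We can now glue the germs $\Gamma_z$ to the germ of $S$ along $C\smallsetminus\mathfrak b$. The result is a germ $\Gamma$ of smooth surface along the compact curve $C$, with a holomorphic map to $S\times S$ extending $(\mathrm{id},\iota)$. By \eqref{eq:glue}, the normal bundle of $C$ in $\Gamma$ is $\cO_C(C)(-\mathfrak b)$. Clifford's theorem gives $2K^2-\deg\mathfrak b\geq2(r-1)$. So by \eqref{eq:large} the degree of this normal bundle satisfies
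\[\nu=K^2-\deg\mathfrak b\geq2r-2-K^2>0.\]

Let $L$ be a line bundle on $S\times S$ of degree $\ell>0$ on the diagonal copy of $C$. The variety $G$ is irreducible, and sections of $L^m$ on $G$ pull back injectively to $\Gamma$. Filtering them by their order of vanishing along $C$, we find
\[h^0(G,L^m)\leq\sum_{j\geq0}\max(m\ell-j\nu+1,\,0)=\frac{\ell^2}{2\nu}\,m^2+O(m).\]
Taking $L$ ample shows that $G$ is a surface. Now take for $L$ the pull-back of $K_S$ by the first projection. It is nef, it has self-intersection $(d-1)K^2$ on $G$, and $\ell=K^2$. Hence $d-1\leq K^2/\nu$, which gives the bound.
\end{proof}

We want to show that the union of $G_u$ and the diagonal is an equivalence relation. For this we need to know that $W_u$ does not come from a quotient of $C_u$.

\begin{lemma}
\label{lem:separate}
Let $E$ be a smooth connected projective curve and let $p_1,p_2\colon E\to C_u$ be morphisms with $p_1$ nonconstant. If $p_1^*\alpha=p_2^*\alpha$ for all $\alpha\in W_u$, then $p_1=p_2$.
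\end{lemma}

\begin{proof}
The map $p_2$ is nonconstant as well. Consider the subfield of $\CC(C_u)$ on which $p_1^*$ and $p_2^*$ agree. Since $r\geq2$, it contains a nonconstant quotient $\varphi$ of two forms in $W_u$, and hence also $\alpha/d\varphi$ for every $\alpha\in W_u$. So it is the function field of a curve from which all the forms in $W_u$ are pulled back. This curve has genus at least $r>\frac12(g+1)$. By the Hurwitz formula it is $C_u$.
\end{proof}

\begin{proposition}
\label{prop:quotient}
For very general $u$ in a nonempty open subset of $U$, the rational map
\[\psi\colon S_u\dashrightarrow\operatorname{Sym}^dS_u,\qquad x\longmapsto x+G_u(x)\]
has degree $d$ onto its image, and this image is birational to a K3 surface.
\end{proposition}

\begin{proof}
We first put the surfaces $G_u$ in a family. Let $L$ be a sufficiently relatively ample line bundle on $\cS\times_U\cS$. Vanishing on the graph of $\iota$ imposes countably many linear conditions on $\HH^0(S_u\times S_u,L^m)$, which depend holomorphically on $u$. At a very general point $u_0$ their rank is maximal for every $m$, so the equations of $G_{u_0}$ extend to sections vanishing on the nearby graphs. After shrinking $U$ around $u_0$, we obtain an irreducible closed analytic subset $\cG\subset\cS\times_U\cS$ of dimension $r+2$ containing the graph of $\iota$, and hence every $G_u$. Let $p_1,p_2$ be the projections from the normalization of $\cG$ to $\cS$. By analytic continuation,
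\begin{equation}
\label{eq:preserve}
p_1^*\Omega=p_2^*\Omega.
\end{equation}

Let $c\in\cC$ be a general point, with $\phi$ as above. Then $p_1$ is finite over a neighbourhood of $c$. Near any point $e$ above $c$, the normalization is smooth and the reduced divisor $E=p_1^{-1}(\cC)$ maps isomorphically to $\cC$. Moreover, $p_2(e)$ lies on $\cC$ only if $p_2(E)\subset\cC$ near $e$. Since $\phi|_\cC$ is a submersion, so is $\phi\circ p_1$. We distinguish two cases.

Suppose that $p_2(e)\notin\cC$. Let $\phi'$ be a Darboux submersion at $p_2(e)$. Then $(\phi',f)$ is a local isomorphism. By \eqref{eq:preserve}, $\phi'\circ p_2$ is a submersion with the same fibres as $\phi\circ p_1$, and we may choose $\phi'$ so that the two maps are equal. This branch of $\cG$ is then the graph of $(\phi',f)^{-1}\circ(\phi,f)$, which is an $\iota$-invariant map.

Suppose that $p_2(E)\subset\cC$ near $e$. The same holds on the whole component of $E$ through $e$, which is proper over $U$. Restricting \eqref{eq:preserve} to it and contracting with lifts of tangent vectors to $U$, we get $p_1^*\alpha_\xi=p_2^*\alpha_\xi$ on its general fibres. By Lemma~\ref{lem:separate}, $p_1=p_2$ on $E$ near $e$. The submersions $\phi\circ p_1$ and $\phi\circ p_2$ have the same fibres and agree on $E$, so they are equal. Hence $p_2=p_1$ or $p_2=\iota\circ p_1$ near $e$. The first possibility is excluded because $\cG$ is not the diagonal.

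Thus, near $c$, the correspondence $G_u$ consists of the graph of $\iota$ and of graphs of $\iota$-invariant maps. It follows that $\psi\circ\iota=\psi$ near $c$. By Zariski density, $\psi(x)=\psi(x')$ for general $(x,x')\in G_u$. The general fibre of $\psi$ is therefore the set $\{x\}\cup G_u(x)$, which has $d$ elements.

Let $T$ be a smooth projective model of the image, and let $\widetilde\psi\colon\widetilde S\to T$ be a resolution of $\psi$. By \eqref{eq:preserve}, $\omega_u$ is the pull-back of the holomorphic form $\omega_T=\frac1d\operatorname{Tr}\omega_u$. The divisor of $\omega_u$ on $\widetilde S$ is the sum of $\widetilde\psi^*\dv\omega_T$ and the ramification divisor. The latter contains $C_u$ because $\psi\circ\iota=\psi$. Hence $\widetilde\psi^*\dv\omega_T$ is exceptional over $S_u$, and $T$ has Kodaira dimension zero. Since $p_g(T)=1$ and $q(T)=0$, the surface $T$ is birational to a K3 surface.
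\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Part (1) is contained in Proposition~\ref{prop:immersion}.

For (2), let $T_u$ be the K3 surface of Proposition~\ref{prop:quotient}. Its rational transcendental Hodge structure is isomorphic to that of $S_u$, which does not depend on $u$. By the Torelli theorem for K3 surfaces, the $T_u$ fall into countably many isomorphism classes. For a fixed K3 surface $T$ and a fixed $d$, the points of the algebraic base for which there is a rational map $S_u\dashrightarrow T$ of degree $d$ form a countable union of constructible sets. By Baire's theorem, one of these sets is Zariski dense. Together with Proposition~\ref{prop:graph}, this proves the first assertion.

If $r>\frac34K^2+1$, then $d=2$. So $\iota$ extends to a birational involution of $S_u$, which is biregular because $S_u$ is minimal. It fixes $C_u$ and preserves $\omega_u$, so its other fixed points are isolated. The quotient has only nodes, it has $q=0$, and $\omega_u$ descends to a form without zeros. Thus $S_u$ is a Todorov surface. This is a constructible condition, so it holds for the general member.

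For (3), Proposition~\ref{prop:immersion} shows that the hypotheses of (2) hold when $r=K^2+1$. Conversely, the branch curve of a Todorov surface has genus $K^2+1$, so it moves in a linear system of dimension $K^2+1$ on the K3 surface. The corresponding double covers have constant periods, since their two-forms are pulled back from the K3 surface. They have variation $K^2+1$, because a surface of general type and a polarized K3 surface have finite automorphism groups.
\end{proof}

%----------------------------------------------------------------------
\section{Good reduction of surfaces with $K^2=p_g=1$}
\label{sec:arith}
%----------------------------------------------------------------------

In this section we prove Theorem~\ref{thm:C}. A complex surface $S$ with ample canonical class and $K^2=p_g=1$ is simply connected \cite{Cat80}. It has Euler number $23$ and signature $-15$, and its canonical curve $C$ is integral of arithmetic genus two.

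In order to have a fine moduli space we need the following lemma, which for the surfaces $X_r$ is proved in \cite{DLM26}.

\begin{lemma}
\label{lem:faithful}
The group $\Aut(S)$ acts faithfully on $\HH^2(S,\ZZ)$.
\end{lemma}

\begin{proof}
Suppose that an automorphism $\sigma$ of prime order $p$ acts trivially. It preserves $\omega$, so its fixed points outside $C$ are isolated, with eigenvalues $(\zeta,\zeta^{-1})$. We use the equivariant signature theorem \cite{AS68}.

If $\sigma$ fixes $C$ pointwise, then $p=2$, because $\omega$ vanishes simply along $C$. The theorem gives $-15=C^2=1$, which is absurd. Otherwise $\sigma$ has exactly $23$ fixed points. At most $2\gamma+2$ of them are smooth points of $C$ and at most $2-\gamma$ are singular points of $C$, so at most six lie on $C$. Summing the signature formula over the nontrivial powers of $\sigma$, we write $-15(p-1)$ as a sum of one term
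\[-\sum_{j=1}^{p-1}\cot\frac{\pi aj}{p}\,\cot\frac{\pi bj}{p}\]
for each fixed point with eigenvalues $(e^{2\pi ia/p},e^{2\pi ib/p})$. Put $\delta=\sum_j\cot^2(\pi j/p)$. This term equals $\delta$ for the points outside $C$, and it is always at least $-\delta$ by the Cauchy--Schwarz inequality. So the sum is nonnegative, a contradiction.
\end{proof}

An integral matrix of finite order which is congruent to the identity modulo $3$ is the identity. By Lemma~\ref{lem:faithful} and \cite{Gie77}, our surfaces together with a basis of $\HH^2(S,\ZZ/3\ZZ)$ therefore have a quasi-projective fine moduli scheme $M$.

\begin{definition}
A set of points of a complex variety is \emph{integral} if it consists of $\Lambda$-points of some model of the variety over a finitely generated subring $\Lambda\subset\CC$.
\end{definition}

We use the following standard facts, for which \cite{JL21} is a convenient reference. The image of an integral set under a morphism is integral. So is its preimage under a finite \'etale cover, by the Chevalley--Weil theorem. A variety with a dense integral set has a normalization with a dense integral set. By the theorems of Siegel and Faltings over finitely generated rings \cite{Lan60,Fal83,Fal84}, integral sets are finite on hyperbolic curves, and on the fine moduli spaces of polarized abelian varieties and of curves of genus at least two with level structure.

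\begin{proposition}
\label{prop:integral}
Every integral subset of $M$ is finite.
\end{proposition}

\begin{proof}
Otherwise there is a normal irreducible variety $V$ of dimension $r>0$, finite over $M$, with a dense integral subset. We may replace $V$ by finite \'etale covers. We begin as in \cite{And96}. After such a cover, the Kuga--Satake construction \cite{Del72} gives a holomorphic map from $V$ to a fine moduli space of polarized abelian varieties. It is algebraic by Borel's theorem \cite{Bor72}, and it is the composite of the period map with a map having discrete fibres. By Faltings' theorem it is constant. Hence the periods are constant on $V$, and $r\leq2$ by Theorem~\ref{thm:B}(1).

If $r=1$, then $V$ is a smooth curve carrying a non-isotrivial smooth family of canonically polarized surfaces. Such a curve is hyperbolic \cite{VZ01}, so it has no infinite integral subset, a contradiction.

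Suppose that $r=2$. By Theorem~\ref{thm:B}(3), the general surface $S_v$ has an involution $\iota$ which is the identity on $C_v$. The automorphism scheme of the family is finite and unramified over $V$, and the canonical curves form a flat family. Therefore \emph{every} $S_v$ has an involution which is the identity on the scheme $C_v$. The fixed scheme of an involution is smooth, so every $C_v$ is a smooth curve of genus two. By Faltings' theorem again, all the curves $C_v$ are isomorphic to one curve $C_0$.

By the holomorphic Lefschetz formula $\iota$ has nine isolated fixed points. The quotient $S_v/\iota$ is thus a K3 surface with nine nodes, on which the image of $C_v$ is an ample smooth curve of genus two. This curve moves in a net, which presents $S_v/\iota$ as a double plane branched along a nodal sextic. The preimage of a general line through a node is a singular stable curve. So the net is not isotrivial, and its members isomorphic to $C_0$ form a family of dimension at most one. As the periods are constant, the polarized surfaces $S_v/\iota$ fall into countably many isomorphism classes. Moreover, $S_v$ is determined up to finitely many choices by the quotient and the branch curve. Hence $V$ is a countable union of subvarieties of dimension at most one, which is impossible.
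\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may enlarge $R$, so we assume that it is a principal ideal domain, and we fix an embedding $k\subset\CC$. On a smooth surface with ample canonical class, in any characteristic, $5K$ is very ample and has no higher cohomology \cite{Eke88}. Every model as in the statement is therefore embedded in $\PP^{11}_R$ by $5K$. It defines an $R$-point of the open subscheme $H$ of the Hilbert scheme which parametrizes smooth surfaces with the corresponding Hilbert polynomial.

These points form an integral subset of $H_\CC$. The connected components of $H_\CC$ meeting it parametrize $5$-canonically embedded surfaces with $K^2=p_g=1$. Adding level structures gives a finite \'etale cover of these components with a morphism to $M$. By Proposition~\ref{prop:integral}, our surfaces fall into finitely many isomorphism classes over $\CC$, and hence over $\bar k$.

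It remains to bound the number of twists of a given model $\cS$. Enlarging $R$, we may assume that $\Aut_R(\cS)$ is finite and \'etale. Let $\cS'$ be another model whose generic fibre becomes isomorphic to that of $\cS$ over a finite extension $k'$. By the theorem of Matsusaka and Mumford \cite{MM64}, the isomorphism extends over the integral closure of $R$ in $k'$. So $\operatorname{Isom}_R(\cS,\cS')$ is a torsor under $\Aut_R(\cS)$, and it determines $\cS'$. By Hermite's theorem there are finitely many such torsors.
\end{proof}

\end{document}
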